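\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}

\begin{document}

\title{Isoperimetric sets of radially symmetric log-concave measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every isoperimetric hypersurface of a smooth, radially decreasing log-concave density on $\R^d$ bounds a star-shaped set. For super-Gaussian densities the half-spaces are the only isoperimetric sets of measure $1/2$. We then treat the laws $Ce^{-|x|^\alpha}dx$ in all dimensions. For $\alpha>2$ the isoperimetric sets of measure less than $1/2$ are unique up to rotation, convex, unbounded and nested. For $1\le\alpha<2$ their complements are convex, and compact isoperimetric hypersurfaces exist exactly when $\alpha<3/2$. For $\alpha=1$ the ball of radius $R$ about the origin is isoperimetric if and only if $R\ge d+1$. This confirms several predictions of Kolesnikov and Zhdanov and corrects one of them.
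\end{abstract}

\maketitle

\section{Introduction}

Let $\mu=\rho\,dx$ be a probability measure on $\R^d$, $d\ge2$, with a positive continuous density. By the surface measure of a Borel set $A$ we mean its weighted perimeter
$$
\mu^+(\partial A)=\int_{\partial^*A}\rho\,d\mathcal H^{d-1},
$$
where $\partial^*A$ is the essential boundary. Put
$$
\I_\mu(t)=\inf\{\mu^+(\partial A):\mu(A)=t\},\qquad 0<t<1.
$$
The sets which attain this infimum are called isoperimetric; we identify sets that differ by a null set. The Minkowski content leads to the same function $\I_\mu$, and its minimizers are isoperimetric in our sense (see \cite{ADG}).

We consider radially symmetric densities $\rho=e^{-v(r)}$, $r=|x|$. The main radial weights, of finite or infinite mass, for which the isoperimetric sets are known are the following.
\begin{itemize}
\item[1)] The Gaussian density: half-spaces \cite{ST}, \cite{Bor}.
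\item[2)] The indicator of a ball: sets cut off by orthogonal spheres \cite{BS}.
\item[3)] The powers $r^p$, $p>0$: balls with the origin on the boundary \cite{DDNT}, \cite{BBCLT}.
\item[4)] Smooth log-convex densities: the balls $B_R$ about the origin. This was conjectured in \cite{RCBM} and proved by Chambers \cite{Ch}, after partial results in \cite{KZ}, \cite{FM}.
\end{itemize}

Much less is known about log-concave densities, which are the natural ones in probability. Their isoperimetric sets need not be balls or half-spaces \cite{RCBM}. Estimates of $\I_\mu$ up to constants were obtained by Huet \cite{Huet}. Kolesnikov and Zhdanov \cite{KZ} studied the exponential power laws
$$
\mu_\alpha=C_\alpha e^{-r^\alpha/\alpha}\,dx,\qquad\alpha\ge1,
$$
on the plane by solving the Euler--Lagrange equation numerically. They found unbounded convex minimizers for $\alpha>2$, and compact convex boundaries, never circular, for $\alpha=1$. They also suggested that compact boundaries disappear at $\alpha=3/2$. As far as we know, none of this has been proved, even for $d=2$.

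We obtain the following results for every $d\ge2$.
\begin{itemize}
\item[1)] If $v$ is convex and increasing, then every isoperimetric set or its complement is a smooth star-shaped domain of revolution (Theorem \ref{star}).
\item[2)] If $v'(r)/r$ is nondecreasing, then the isoperimetric sets of measure $1/2$ are the half-spaces. This gives the exact Cheeger constant (Theorem \ref{half}).
\item[3)] For $\mu_\alpha$, $\alpha>2$, there is exactly one isoperimetric set of each measure, up to rotation. Those of measure less than $1/2$ form a nested family of unbounded strictly convex sets, characterized by an ODE (Theorem \ref{super}).
\item[4)] For $\mu_1$ the ball $B_R$ is isoperimetric if and only if $R\ge d+1$, and then it is the only minimizer (Theorem \ref{expo}). So the numerical conclusion of \cite{KZ} about circles is right only for $R<3$. We obtain $\I_{\mu_1}$ exactly outside an interval of length $O(d^{-1/2})$ about $1/2$.
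\item[5)] For $1\le\alpha<2$ the isoperimetric sets of measure greater than $1/2$ are strictly convex. They are all unbounded if $\alpha\ge3/2$, and the large ones are bounded if $\alpha<3/2$ (Theorems \ref{expo} and \ref{sub}).
\end{itemize}
For $1\le\alpha<2$ we do not prove uniqueness, except in the range given in 4).

Sections 2 and 3 reduce the problem to the study of a plane curve. This reduction is known; compare \cite{KZ}, \cite{MHH}, \cite{Ch}. General potentials are treated in Section 4 and the laws $\mu_\alpha$ in Section 5. From Chambers \cite{Ch} we borrow the idea, in the spirit of Alexandrov reflection, of comparing two arcs of the curve at equal distances from the axis. Our main new tool is the quantity $D$ of Section 4, which measures the deviation of the curve from a conic with a focus at the origin. Both thresholds $3/2$ and $d+1$ come from one linear equation for $D$.

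\section{Existence, regularity and stability}

{\bf Assumption:} $\mu=\rho\,dx=e^{-v(r)}dx$ is a probability measure, $v\in C^1[0,\infty)\cap C^\infty(0,\infty)$, and $v'>0$, $v''\ge0$ on $(0,\infty)$. We write $V(x)=v(|x|)$.

\smallskip
We use the following known facts.
\begin{itemize}
\item[1)] Isoperimetric sets of every measure exist \cite[Section 2]{RCBM}. The function $\I_\mu$ is concave and symmetric about $1/2$ \cite{Mil}.
\item[2)] Since $\rho$ is locally Lipschitz, an isoperimetric set $A$ is locally an almost minimizer of perimeter. Hence $\Sigma=\partial A$ is a $C^1$ hypersurface outside a closed set of dimension at most $d-8$. Blow-ups of $A$ are minimizing cones, and a point at which a blow-up is a half-space is regular. The regular part is smooth away from the origin (see \cite{Tam}, \cite{Mor}).
\item[3)] Let $n$ be the unit normal pointing into $A$. On the smooth part of $\Sigma$
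\begin{equation}\label{cmc}
\operatorname{div}_\Sigma n=\langle\nabla V,n\rangle-c,
\end{equation}
where the constant $c$ is the derivative of $\mu^+(\partial A)$ with respect to $\mu(A)$ under deformations. Moreover,
$$
Q(\xi)=\int_\Sigma\Bigl(|\nabla\xi|^2-\bigl(|\mathrm{II}|^2+\nabla^2V(n,n)\bigr)\xi^2\Bigr)\rho\,d\mathcal H^{d-1}\ge0
$$
for all Lipschitz $\xi$ with compact support in the smooth part and $\int_\Sigma\xi\rho=0$ \cite[Section 3]{RCBM}.
\item[4)] If $v''(R)>0$, then $B_R$ is not isoperimetric \cite[Theorem 3.10]{RCBM}.
\end{itemize}
By 1) and 3), $c$ is a supergradient of $\I_\mu$ at $\mu(A)$. Therefore
\begin{equation}\label{small}
c>0\quad\Longrightarrow\quad\mu(A)\le1/2.
\end{equation}

Let $L\xi=\Delta_\Sigma\xi-\langle\nabla V,\nabla\xi\rangle+(|\mathrm{II}|^2+\nabla^2V(n,n))\xi$ be the operator of the form $-Q$. Computing the variation of the mean curvature under translations, one gets the standard identity
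\begin{equation}\label{transl}
L\langle n,e_1\rangle=\nabla^2V(n,e_1).
\end{equation}
The next lemma is also a standard use of stability.

\begin{lemma}\label{nodal}
Let $\Sigma$ be a smooth isoperimetric boundary with $0\notin\Sigma$, and let $\xi$ be a bounded smooth function on $\Sigma$. Suppose that $L\xi\ge0$ and $L\xi\not\equiv0$ on every component of $\{\xi>0\}$. Then $\{\xi>0\}$ is connected.
\end{lemma}
\begin{proof}
For a component $\Omega$ and a cutoff function $\eta$ we have
$$
Q(\eta\xi1_\Omega)=\int_\Omega\bigl(\xi^2|\nabla\eta|^2-\eta^2\xi L\xi\bigr)\rho\,d\mathcal H^{d-1}.
$$
Since $\Sigma$ has finite weighted area, this is negative if $\eta=1$ on a large ball and $|\nabla\eta|\le1$. Two components would give a linear combination with zero mean and $Q<0$.
\end{proof}

\section{Symmetrization and the generating curve}

Put $k=d-2$. Let $y=r\sin\theta$ be the distance to the $x_1$-axis, where $x_1=r\cos\theta$, $\theta\in[0,\pi]$. The spherical symmetrization of $A$ is the set
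$$
A^*=\{\theta<f(r)\}
$$
which meets every sphere about the origin in a set of the same area as $A$ does.

\begin{lemma}\label{symm}
If $A$ is isoperimetric, then so is $A^*$, and $\partial A^*$ has no singular points. Suppose also that $f$ is continuous and that $\{0<f<\pi\}$ is an interval on which $f$ is smooth. Then $A$ is a rotation of $A^*$.
\end{lemma}
\begin{proof}
We apply two theorems of Cagnetti, Perugini and St\"oger to $A\cap B_R$. By \cite[Theorem 1.1]{CPS}, symmetrization does not increase the Euclidean perimeter in any radially symmetric Borel set. So $A^*$ is isoperimetric, and $A\cap B_R$ and $A^*\cap B_R$ have the same Euclidean perimeter for almost every $R$. By \cite[Theorem 1.2]{CPS}, under our condition on $f$ this equality implies that the two sets differ by an orthogonal map. Now let $R\to\infty$.

The singular set of $\partial A^*$ is $O(d-1)$-invariant and has dimension at most $d-8$. So it lies on the axis, and it is empty for $d<8$. A blow-up at a point of the axis is bounded by minimal cones $\{\theta=\mathrm{const}\}$. For $d\ge3$ such a cone is a hyperplane, so the point is regular.
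\end{proof}

Thus $\partial A^*$ is generated by curves in the half-plane $(x_1,y)$ which can meet the axis only orthogonally. Parametrize such a curve by arc length $s$, so that its tangent is $(\cos\varphi,\sin\varphi)$ and $n=(\sin\varphi,-\cos\varphi)$. Put
$$
\psi=\varphi-\theta,\qquad\kappa=\varphi',\qquad\lambda=-\frac{\cos\varphi}{y},\qquad\sigma=v'(r)\sin\psi.
$$
A prime means $d/ds$, except in $v'$ and $v''$. The principal curvatures are $\kappa$ and, with multiplicity $k$, $\lambda$. Equation \eqref{cmc} becomes
\begin{equation}\label{ode}
\kappa+k\lambda=\sigma-c.
\end{equation}
We also have
\begin{equation}\label{polar}
r'=\cos\psi,\quad\theta'=\frac{\sin\psi}{r},\quad\psi'=\kappa-\frac{\sin\psi}{r},\quad r\lambda=\sin\psi-\cot\theta\cos\psi.
\end{equation}

The spherical slices of $A^*$ are caps, so $\cos\psi=-\langle n,e_\theta\rangle\ge0$, and we take $|\psi|\le\pi/2$. If $\psi=\pm\pi/2$ at a point off the axis, then $\psi'=0$ and $\kappa=\lambda=\pm1/r$ there. The circle about the origin through this point then solves \eqref{ode} with the same data, so it coincides with the curve. Consequently, every component of $\partial A^*$ is either a sphere about the origin or is generated by a curve of the following kind.

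\begin{definition}
A solution of \eqref{ode} on $(0,\ell)$ is \emph{admissible} if $y>0$ and $|\psi|<\pi/2$, it starts on the axis with $\varphi(0)=\pi/2$, and as $s\to\ell$ it either meets the axis orthogonally or goes to infinity. It is \emph{proper} if, in addition, $r_0=x_1(0)>0$.
\end{definition}

Along an admissible curve $r$ increases strictly and $-\pi/2<\varphi<3\pi/2$. The mirror image $x_1\mapsto-x_1$ of an admissible curve is admissible. It corresponds to the reflected complement of the set. It replaces $\theta,\varphi$ by $\pi-\theta,\pi-\varphi$ and changes the signs of $\psi,\kappa,\lambda,\sigma,c$.

\section{Stationary sets of revolution}

\subsection{Three identities}

Along an admissible curve define
$$
F=y^{k+1}\Bigl(\lambda+\frac{c}{k+1}\Bigr),\qquad\omega=y^{k+1}\rho\,(\kappa-\lambda),\qquad D=\kappa-\lambda\sin^2\psi.
$$

\begin{lemma}\label{ident}
One has
\begin{gather}
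F'=\sigma y^ky',\qquad\lambda'=(\kappa-\lambda)\frac{y'}{y},\label{F}\\
\omega'=y^{k+1}\rho\cos\psi\,\Bigl(v'\lambda+\Bigl(v''-\frac{v'}{r}\Bigr)\sin\psi\Bigr),\label{om}\\
\psi'=D-\sin\psi\cos\psi\,\frac{y'}{y},\qquad(y\tan\psi)'=\frac{yD}{\cos^2\psi},\label{psi}\\
(y^{k+1}D)'=(v'-2\lambda\sin\psi)\,r'\,y^{k+1}D+q\,y^k\cos\psi,\label{D}
\end{gather}
where
$$
q=v''y\sin\psi+(2\lambda\sin^2\psi-c)\sin\varphi\cos\psi.
$$
At an endpoint on the axis $F=\omega=0$ and $\kappa=\lambda=(\sigma-c)/(k+1)$. In all cases $\liminf_{s\to\ell}|\omega|=0$.
\end{lemma}
\begin{proof}
Formulas \eqref{F} follow from $y\lambda=-\cos\varphi$ and \eqref{ode}. Integrating the first one gives the values on the axis. Next,
\begin{equation}\label{umb}
y^{k+1}(\kappa-\lambda)=y^{k+1}\sigma-(k+1)F,
\end{equation}
and the right-hand side has derivative $y^{k+1}\sigma'$. Since $\sigma'=(v''\sin\psi+v'\psi')\cos\psi$, we get \eqref{om}. Formulas \eqref{psi} follow from \eqref{polar} and the identity
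\begin{equation}\label{beta}
\sin\varphi\cos\psi=\beta\sin\theta,\qquad\beta:=1-\lambda r\sin\psi.
\end{equation}
Differentiating $D=\sigma-c-(k+\sin^2\psi)\lambda$, we find
$$
D'=v''\sin\psi\cos\psi+(v'-2\lambda\sin\psi)\cos\psi\,\psi'-(k+\sin^2\psi)(D-\lambda\cos^2\psi)\frac{y'}{y}.
$$
Substituting \eqref{psi} and $(k+\sin^2\psi)\lambda=\sigma-c-D$ gives \eqref{D}.

Finally, suppose that $r\to\infty$ and eventually $|\omega|\ge\varepsilon$. Then $y|\kappa|\ge\varepsilon e^vr^{-k}-1$. Since $v$ grows at least linearly, $|\kappa|\to\infty$. This is impossible because $\varphi$ is bounded.
\end{proof}

To see the meaning of $D$, consider any curve with $0<\psi<\pi/2$ and regard $U=1/r$ as a function of $\zeta=\cos\theta$. Formulas \eqref{polar} and \eqref{psi}, which do not use \eqref{ode}, give
\begin{equation}\label{conic}
U_\zeta=\frac1{y\tan\psi},\qquad U-\zeta U_\zeta=\frac{\lambda}{\sin\psi},\qquad\operatorname{sign}U_{\zeta\zeta}=\operatorname{sign}D.
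\end{equation}
So $D\equiv0$ exactly when $U$ is affine, that is, on the symmetric conics with a focus at the origin.

\subsection{Comparison of two branches}

Suppose that $0<\varphi<\pi$ on $(s_0,s_e)$, $\varphi(s_e)=\pi$ and $\kappa(s_e)>0$. We call the arc $(s_0,s_e)$ the ascending branch. The maximal arc after $s_e$ on which $\varphi>\pi$ is the descending branch. We parametrize both by $y$, mark them by the indices $1$ and $2$, and put $y_e=y(s_e)$. By \eqref{F},
\begin{equation}\label{flux}
y^{k+1}(\lambda_1-\lambda_2)=F_1-F_2=\int_y^{y_e}(\sigma_2-\sigma_1)z^k\,dz.
\end{equation}
At a level where $\psi_1=\psi_2$, equations \eqref{ode} and \eqref{psi} give
\begin{equation}\label{touch}
\begin{gathered}
D_2-D_1=\sigma_2-\sigma_1+(k+\sin^2\psi)(\lambda_1-\lambda_2),\\
\frac{d}{dy}(\psi_2-\psi_1)=-\frac{D_1}{|\sin\varphi_1|}-\frac{D_2}{|\sin\varphi_2|}.
\end{gathered}
\end{equation}

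\begin{lemma}\label{refl}
{\rm a)} Let $D(s_e)>0$, and suppose that at every point of $(s_0,s_e)$ either $D\ge0$ or $\varphi+\psi\le\pi$. Then $s_0>0$, and the descending branch reaches the level $y(s_0)$ with $F_2<F_1$.

{\rm b)} Let $v'$ be constant, let $D<0$ on $(s_0,s_e]$, and let the descending branch reach the axis. Then $s_0>0$, and $F_2>F_1$ at the level $y(s_0)$.
\end{lemma}
\begin{proof}
a) Since $\psi'(s_e)=D(s_e)>0$, we have $\psi_2>\psi_1$ just below $y_e$. Let $y$ decrease. Note that $r_2>r_1$ and $\psi_2>\varphi_2-\pi>0$. So, as long as $\psi_2>\psi_1$, we have $\sigma_2>\sigma_1$, and $F_1-F_2$ is positive and grows. In particular $\lambda_2<\lambda_1$, that is,
$$
\varphi_2-\pi>\pi-\varphi_1.
$$
Hence the descending branch does not terminate during this process.

Suppose that $\psi_2=\psi_1$ for the first time at a level above $y(s_0)$. There $\psi_1=\psi_2>\pi-\varphi_1$, so $D_1\ge0$ by hypothesis. By \eqref{touch}, $D_2>D_1$ and $\frac d{dy}(\psi_2-\psi_1)<0$. This is impossible, since $\psi_2>\psi_1$ above this level. So $F_1-F_2$ grows all the way down to $y(s_0)$. As $F$ vanishes on the axis, $s_0>0$.

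b) Now $\psi_2<\psi_1$ just below $y_e$. While this holds, $\sigma_2<\sigma_1$ and $F_2-F_1$ grows as $y$ decreases. At a first level with $\psi_1=\psi_2$ we would have $D_2<D_1<0$ and $\frac d{dy}(\psi_2-\psi_1)>0$, which is impossible. We conclude as in a).
\end{proof}

\subsection{Star-shaped sets and half-spaces}

\begin{proposition}\label{pos}
Every proper curve has $c>0$ and $\psi>0$. The only admissible curve starting at the origin is the ray $x_1=0$.
\end{proposition}
\begin{proof}
\emph{Step 1.} Consider an admissible curve with $c\le0$. Suppose that $0<\varphi(s_0)<\pi$ and that $\psi>0$, $D>0$ just after $s_0$. If $c=0$, suppose also that $s_0=0$. We claim that $\varphi$ reaches $\pi$ at a first point $s_e>s_0$ and that $D>0$ on $(s_0,s_e]$. Thus Lemma \ref{refl} a) applies.

While $D>0$, the function $y\tan\psi$ increases, so $\psi>0$ and $\varphi>0$. Suppose that $D$ has a first zero and that $\varphi<\pi$ before it. At this zero $(k+\sin^2\psi)\lambda=\sigma-c>0$. So $q\ge0$ just before it, and the linear equation \eqref{D} shows that $D$ cannot vanish there.

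It remains to exclude that $\varphi<\pi$ on all of $(s_0,\ell)$. In that case $y$ increases and $r\to\infty$. If $y$ is bounded, then $d\theta/d\log r=\tan\psi$ is eventually bounded below by a positive constant, which is absurd. If $y\to\infty$, then $\lambda\to0$. Eventually $q\ge0$: this is clear if $c<0$, while for $c=0$ we have $\lambda>0$ by \eqref{F}. By \eqref{D}, $y^{k+1}D$ grows at least exponentially in $r$. Hence $\kappa\to\infty$, which is again absurd.

\emph{Step 2.} If a proper curve has $c\le0$, then $\lambda(0)>0$. So $q>0$, and hence $D>0$, for small $s>0$. Step 1 with $s_0=0$ contradicts Lemma \ref{refl} a).

\emph{Step 3.} Suppose that $x_1(0)\ge0$, $c>0$, and $\psi$ has a first zero $s_0\ge0$. This includes the case $x_1(0)=0$, where $s_0=0$. We claim that $\lambda(s_0)\ge-c/(k+1)$. For $s_0=0$ equality holds. If $s_0>0$ and $\theta(s_0)\ge\pi/2$, then $\lambda(s_0)\ge0$. Otherwise $0<\varphi<\pi$ on $(0,s_0)$, so $F(s_0)>0$ by \eqref{F}. This proves the claim, and therefore $D(s_0)=-c-k\lambda(s_0)<0$.

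Pass to the mirror image. Now $c<0$, $F(s_0)\le0$, $D(s_0)>0$, and $\psi>0$ just after $s_0$ by \eqref{psi}. By Step 1 and Lemma \ref{refl} a), the descending branch contains a point with $F<0$. From this point on, while $\varphi>\pi$, we have $\sigma>0$ and $F'<0$, so $\kappa>\lambda>0$ by \eqref{umb}. Hence $\varphi$ increases and the curve reaches the axis with $F<0$, a contradiction.

\emph{Step 4.} By Step 3 and mirror symmetry, a curve starting at the origin has $c=0$. For small $s$, equations \eqref{F} and \eqref{ode} give
$$
\sup_{(0,s)}|\kappa|\le C\sup_{(0,s)}|\psi|\le2Cs\sup_{(0,s)}|\kappa|.
$$
So $\kappa=0$ near $s=0$, and the curve is the ray.
\end{proof}

Along a proper curve both $r$ and $\theta$ increase. The hypersurface it generates therefore divides $\R^d$ into a star-shaped domain $K\ni0$ and an unbounded domain $E$, and $n$ points into $E$. We keep this notation below.

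\begin{theorem}\label{star}
The boundary of an isoperimetric set is a sphere about the origin, a hyperplane through the origin, or, after a rotation, the hypersurface generated by a proper curve. In the last case it is smooth, it bounds a star-shaped domain $K$ containing the origin, and $\mu(K)\ge1/2$.
\end{theorem}
\begin{proof}
Let $A$ be isoperimetric. If $0\in\partial A^*$, then $\partial A^*$ contains the hyperplane $x_1=0$ by Proposition \ref{pos}, and so $A^*$ is a half-space. Otherwise apply Lemma \ref{nodal} to $\xi=1$. The function
$$
L1=\kappa^2+k\lambda^2+v''\sin^2\psi+\frac{v'}{r}\cos^2\psi
$$
is positive off the axis, so $\partial A^*$ is connected. It is therefore a sphere about the origin or, up to a mirror image, it is generated by a proper curve. For a sphere, $A=A^*$. In the other cases $A$ is a rotation of $A^*$ by Lemma \ref{symm}. Finally, $\mu(E)\le1/2$ by \eqref{small}.
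\end{proof}

\begin{theorem}\label{half}
Let $v'(r)/r$ be nondecreasing. Then every proper curve has $\lambda\le0$, and the isoperimetric sets of measure $1/2$ are exactly the half-spaces through the origin. In particular,
$$
\inf_A\frac{\mu^+(\partial A)}{\min(\mu(A),1-\mu(A))}=2\int_{\{x_1=0\}}\rho\,d\mathcal H^{d-1}.
$$
\end{theorem}
\begin{proof}
Let $s_1$ be the left endpoint of a component of $\{\lambda>0\}$. Then $\omega(s_1)\ge0$, since either $s_1=0$, or $\varphi(s_1)=\pi/2$ and $\kappa(s_1)\ge0$. We have $v''\ge v'/r$, so by \eqref{om} $\omega$ increases strictly while $\lambda>0$. Then $\kappa>\lambda>0$, so $\varphi$ increases in $(\pi/2,3\pi/2)$ and $\lambda$ stays positive. Thus $\omega$ is positive and increasing on $(s_1,\ell)$, contrary to Lemma \ref{ident}.

Hence $\lambda\le0$, so $x_1\ge r_0$ on the curve. It follows that $E\subset\{x_1>r_0\}$ and $\mu(E)<1/2$. Spheres are excluded because $v''>0$. By Theorem \ref{star} only hyperplanes remain at measure $1/2$. The last formula follows from the concavity of $\I_\mu$.
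\end{proof}

\section{Isoperimetric sets of the exponential power laws}

From now on $\mu=\mu_\alpha$, $\alpha\ge1$, $\alpha\ne2$. Put
$$
a=\alpha-1,\qquad\gamma=2-\alpha=1-a,
$$
so that $v'=r^a$. On a proper curve let a dot denote $d/d\log r$, and put
$$
\chi=\frac{r\kappa}{\sin\psi},\qquad\Lambda=\frac{r\lambda}{\sin\psi}=1-\cot\theta\cot\psi,\qquad b=\frac{\dot y}{y}=1+\cot\theta\tan\psi.
$$
From \eqref{ode}, \eqref{polar} and \eqref{F} we get
\begin{gather}
\dot\theta=\tan\psi,\quad\dot\psi=(\chi-1)\tan\psi,\quad\dot\sigma=(\chi-\gamma)\sigma,\quad\dot\lambda=b(\kappa-\lambda),\label{dots}\\
\dot\kappa=(r^\alpha-kb)\kappa-\gamma\sigma+kb\lambda,\label{kap}\\
\dot\chi=\chi(2-\chi)+r^\alpha(\chi-\gamma)-kb(\chi-\Lambda),\label{chi}\\
\dot\Lambda=\Lambda(2-\Lambda)+\frac{1-\Lambda}{\cos^2\psi}(\chi-\Lambda).\label{Lam}
\end{gather}
With $\beta$ as in \eqref{beta},
\begin{equation}\label{q}
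q=\bigl(a\sigma+(2\lambda\sin^2\psi-c)\beta\bigr)\sin\theta.
\end{equation}

\begin{lemma}\label{order}
On a proper curve, off the axis, $\kappa>\lambda$ if $\alpha>2$ and $\kappa<\lambda$ if $\alpha<2$.
\end{lemma}
\begin{proof}
We must show that $\gamma\omega<0$. If not, then, since $\omega(0)=0$, there is $s_1>0$ at which $\gamma\omega\ge0$ and $\gamma\omega'\ge0$. By \eqref{om}, $\omega'$ has the sign of $\Lambda-\gamma$. By \eqref{Lam}, $\gamma\dot\Lambda\ge\alpha\gamma^2>0$ wherever $\Lambda=\gamma$ and $\gamma\omega\ge0$. Hence $\gamma\omega'>0$ on $(s_1,\ell)$, contrary to Lemma \ref{ident}.
\end{proof}

\begin{proposition}\label{convex}
Let $1\le\alpha<2$. A proper curve which generates an isoperimetric boundary satisfies $0<\kappa\le\lambda$ on $[0,\ell)$. Consequently $K$ is strictly convex and $\sigma>c$.
\end{proposition}
\begin{proof}
We first note that
\begin{equation}\label{term}
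\kappa\text{ cannot be negative on an interval }(s_1,\ell).
\end{equation}
Indeed, if the curve returns to the axis, then $\varphi$ tends to $3\pi/2$ from below. Let $r\to\infty$ and $\kappa<0$ on $(s_1,\ell)$. Then $r\sin\psi$ decreases, so $\sigma\to0$. Either eventually $\theta\ge\pi/2$, or $y\to\infty$; in both cases $\liminf\lambda\ge0$. So $\limsup\kappa\le-c<0$, which is impossible.

If $\kappa(0)=\lambda(0)\le0$, then Lemma \ref{order} and \eqref{F} give $\kappa<\lambda<0$ on $(0,\ell)$, contrary to \eqref{term}. So $\kappa(0)>0$. Suppose that $\kappa$ has a first zero $s_1$. Then $\lambda>0$ on $[0,s_1]$.

\emph{Case 1: $\varphi(s_1)<\pi$.} On $(0,s_1]$ we have $b>0$ and $0<\beta<1$. By \eqref{chi}, $\dot\chi>0$ at the points of this interval where $\chi=\gamma$. Since $\chi(s_1)=0$, we have $\chi<\gamma$ on $(0,s_1]$, so $\sigma$ decreases there. As $D(s_1)<0$, equation \eqref{D} shows that $q<0$ somewhere on $(0,s_1)$. At such a point $a\sigma<c$ by \eqref{q}. Hence
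\begin{equation}\label{ac}
a\sigma(s_1)<c.
\end{equation}
Using \eqref{ode}, rewrite \eqref{kap} as
$$
\dot\kappa=\bigl(r^\alpha-(k+1)b\bigr)\kappa+\sigma\Xi,\qquad\Xi=b\Bigl(1-\frac c\sigma\Bigr)-\gamma.
$$
Clearly $\Xi(s_1)\le0$. Let $(s_1,s_2)$ be the maximal interval on which $\chi<\gamma$ and $\varphi<\pi$. On it $b>0$, and $\sigma$ and $\psi$ decrease. We claim that $\Xi<0$ on it. This is clear where $\sigma\le c$. Where $\sigma>c$ and $\theta<\pi/2$, both positive factors $b$ and $1-c/\sigma$ are smaller than at $s_1$. Where $\sigma>c$ and $\theta\ge\pi/2$, we have $b\le1$, so $\Xi\le a-c/\sigma<0$ by \eqref{ac}. Therefore $\kappa<0$ on $(s_1,s_2)$. This forces $s_2=\ell$ and contradicts \eqref{term}.

\emph{Case 2: $\varphi(s_1)\ge\pi$.} Where $\varphi\ge\pi$ we have $b\lambda\le0$. By \eqref{kap}, $\kappa$ becomes negative after $s_1$ and stays negative while $\varphi\ge\pi$. By \eqref{term}, $\varphi$ drops below $\pi$. So the set where $\langle n,e_1\rangle=\sin\varphi$ is positive is disconnected. On this set \eqref{transl} gives
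$$
L\sin\varphi=r^{a-1}\bigl(a\sin\varphi+\gamma\sin\theta\cos\psi\bigr),
$$
which is positive off the axis. This contradicts Lemma \ref{nodal}.
\end{proof}

\subsection{The super-Gaussian case}

\begin{theorem}\label{super}
Let $\alpha>2$ and $0<t<1/2$. Up to rotation, $\mu_\alpha$ has exactly one isoperimetric set $E_t$ of measure $t$. It is unbounded and strictly convex. When placed on a common axis, the sets $E_t$ increase with $t$, and they are exactly the sets $E$ bounded by proper curves. The isoperimetric sets of measure $1/2$ are half-spaces.
\end{theorem}
\begin{proof}
By Theorems \ref{star} and \ref{half} and facts 1) and 4) of Section 2, it suffices to show that the sets $E$ bounded by proper curves are strictly convex and that any two distinct ones are strictly nested.

\emph{Step 1. The shape of a proper curve.} By Theorem \ref{half}, $0<\theta<\varphi\le\pi/2$. So $r,y\to\infty$ and $b>0$. By Lemma \ref{order}, $\lambda$ increases strictly; hence $\lambda<0$ and $\chi(0)<0$.

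If $\chi\le\gamma$ at some $s>0$, then \eqref{chi} gives $\dot\chi\le-\chi^2$ from there on, and $\chi$ blows up at a finite $r$. So $\chi>\gamma$ and $\dot\sigma>0$. Since $F/y^{k+1}\to c/(k+1)$, formula \eqref{F} shows that
\begin{equation}\label{lim}
\sigma\uparrow c,\qquad\psi\to0.
\end{equation}

We use the following observation twice. Suppose that $\dot g=Pg+\Xi$ with smooth coefficients, that $g<0$ initially, and that $\dot\Xi>0$ wherever $g\ge0$. If $g$ has a first zero, then $\Xi\ge0$ there, and so $\Xi$ and $g$ are positive at all later points.

First take $g=\chi-1$. By \eqref{chi} we can take
$$
\Xi=1+ar^\alpha-k(\cot\theta\cot\psi+\cot^2\theta).
$$
Here $\dot\Xi>0$ where $\chi\ge1$, because there $\dot\psi\ge0$. If $g$ had a zero, $\psi$ would eventually increase, contrary to \eqref{lim}. So $\chi<1$, and $\psi$ and $b$ decrease.

Next take $g=\kappa$ and $\Xi=-\gamma\sigma+kb\lambda$, as in \eqref{kap}. Now $\dot\Xi>0$ everywhere. If $\kappa$ had a zero, then eventually $\dot\sigma\ge|\gamma|\sigma$, contrary to \eqref{lim}. So $\lambda\le\kappa<0$, and $E$ is strictly convex.

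By \eqref{polar}, $(\cos\psi/\sin\theta)'=-(\kappa-\lambda)\sin\psi/\sin\theta$. Hence the function
$$
m=\frac{\cos\psi}{y\sin\theta}
$$
has negative derivative.

\emph{Step 2. Two curves.} Parametrize proper curves by $\tau=\pi/2-\psi\in[0,\pi/2)$. Then
\begin{equation}\label{tau}
\frac{d\log r}{d\tau}=\frac{\cos\psi}{h},\qquad\frac{d\theta}{d\tau}=\frac{\sin\psi}{h},
\end{equation}
where
$$
h=\sin\psi-r\kappa=cr-(r^\alpha-k-1)\sin\psi-k\cot\theta\cos\psi>0.
$$
Take two proper curves, marked by the indices $1$ and $2$, and compare them at equal $\tau$. Put $Z=r_2/r_1$, $\delta=\theta_2-\theta_1$ and $M=(Zm_1m_2)^{1/2}$. Then $\sigma_2=Z^a\sigma_1$, and
$$
G:=\frac{h_1-h_2}{r_1}=c_1-c_2Z+(Z^\alpha-1)\sigma_1-kM\sin\delta.
$$
For $\tau>0$ the derivatives of $Z$ and $\delta$ have the sign of $G$. So at a zero $\tau>0$ of $G$
\begin{equation}\label{G}
\frac{dG}{d\tau}=(Z^\alpha-1)\frac{d\sigma_1}{d\tau}-k\frac{dM}{d\tau}\sin\delta,\qquad\frac{d\sigma_1}{d\tau}>0,\quad\frac{dM}{d\tau}<0.
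\end{equation}
We claim that neither of the following can occur:
\begin{equation}\label{bad}
Z>1,\ \ \delta\ge0,\ \ G>0;\qquad\qquad Z<1,\ \ \delta\le0,\ \ G<0.
\end{equation}
Exchanging the curves exchanges the two situations, so consider the first. By \eqref{G} it persists for all later $\tau$. Then $\sigma_2/\sigma_1=Z^a>1$ increases, and its limit is $c_2/c_1$ by \eqref{lim}. Hence
$$
c_2-\sigma_2\ge\frac{c_2}{c_1}(c_1-\sigma_1)>c_1-\sigma_1>0.
$$
But then $G\le(c_1-\sigma_1)-Z(c_2-\sigma_2)<0$. This proves the claim.

\emph{Step 3. Nesting.} We have $\delta(0)=0$ and may assume $Z(0)\ge1$.

If $Z(0)=1$, then $G(0)=(c_1-c_2)/(k+1)$ by Lemma \ref{ident}, so the claim forces $c_1=c_2$. Near the axis both curves solve
$$
\frac{dx_1}{dy}=\cot\varphi,\qquad\cos\varphi=y^{-k}\int_0^y(c-\sigma)z^k\,dz,
$$
where $\sigma$ is a Lipschitz function of $(x_1,\varphi)$. By Gronwall's lemma the curves coincide.

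Let $Z(0)>1$. While $Z>1$ we have $\delta\le0$, since otherwise $\delta>0$ and $G>0$ at some point. Suppose that $Z$ first equals $1$ at $\tau_1$. There $G\le0$ and $\delta\le0$. If $G<0$ or $k\delta<0$ at $\tau_1$, then, in view of \eqref{G}, the second situation in \eqref{bad} occurs just after $\tau_1$. Otherwise $G=k\delta=0$ at $\tau_1$, so $c_1=c_2$. Uniqueness for \eqref{tau}, whose first equation does not involve $\theta$ if $k=0$, then gives $Z\equiv1$, a contradiction.

Thus $r_2>r_1$ and $\theta_2\le\theta_1$ for all $\tau$. Since $\theta$ increases with $r$ along the first curve, the second set $E$ is strictly contained in the first and has smaller measure.
\end{proof}

\begin{remark}
For $d=2$ the function $u=r\sin\psi$ solves $du/dr=v'u-cr$, and $0<u\le r$. So $E_t=\{\theta<f(r)\}$, where
$$
u(r)=c\,e^{v(r)}\int_r^\infty ze^{-v(z)}dz,\qquad f(r)=\int_{r_0}^r\frac{u\,dz}{z\sqrt{z^2-u^2}},\qquad u(r_0)=r_0.
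$$
These are the sets proposed in \cite{KZ}.
\end{remark}

\subsection{The exponential case}

\begin{theorem}\label{expo}
Let $\mu=C_1e^{-r}dx$. Every isoperimetric hypersurface bounds a compact strictly convex set of measure at least $1/2$. The ball $B_R$ is isoperimetric if and only if $R\ge d+1$, and then it is the only isoperimetric set of its measure. In particular,
$$
\I_\mu\Bigl(e^{-R}\sum_{j=0}^{d-1}\frac{R^j}{j!}\Bigr)=\frac{R^{d-1}e^{-R}}{(d-1)!},\qquad R\ge d+1.
$$
\end{theorem}
\begin{proof}
Let $\mathbb E$ denote the average over the unit sphere, and let $\zeta=\cos\theta$.

\emph{Step 1. Half-spaces through the origin are not isoperimetric.} For $d=2$ a line through the origin has surface measure $1/\pi>0.318$. The disc of measure $1/2$ has radius $R>5/3$, so its surface measure is $Re^{-R}<0.315$.

For $d\ge3$ the function $\xi=r-k-1$ has zero mean on the hyperplane, and $Q(\xi)$ is a positive multiple of
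$$
\frac1{k!}\int_0^\infty\Bigl(1-\frac{(r-k-1)^2}{r}\Bigr)r^ke^{-r}dr=-\frac1k.
$$
A point has zero capacity in $\R^{d-1}$. So we can cut $\xi$ off near the origin and at infinity, keeping zero mean and $Q<0$.

\emph{Step 2. $B_R$ is not isoperimetric for $R<d+1$.} If $R\le1$, the divergence theorem gives
$$
\mu^+(\partial B_R)=\int_{B_R}\frac{d-r}{R}\,d\mu>\mu(B_R).
$$
The exterior $A$ of a ball about the origin with $\mu(A)=\mu(B_R)$ does better, because $\mu^+(\partial A)=\int_A(1-\frac{d-1}r)\,d\mu<\mu(A)$.

Let $1<R<d+1$. Consider the ellipsoids $1/r=N+\varepsilon\zeta$, where $N=N(\varepsilon)=1/R+O(\varepsilon^2)$ is chosen to keep the enclosed measure constant. Let $S(\varepsilon)$ be the surface measure. By \eqref{conic}, $\cot\psi=\varepsilon y$, $\lambda=N\sin\psi$ and $\kappa=N\sin^3\psi$. Hence
$$
\kappa+k\lambda-\sigma=(k+1)N-1-\tfrac12\bigl((d+1)N-1\bigr)\varepsilon^2y^2+O(\varepsilon^4).
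$$
We have $\partial_\varepsilon r=-r^2(\zeta+dN/d\varepsilon)$. So the first variation formulas give
$$
\frac{dS}{d\varepsilon}=C(\varepsilon)\bigl((d+1)N-1\bigr)\varepsilon^2\operatorname{Cov}(\zeta,y^2)+O(\varepsilon^4),
$$
where $C$ is continuous and positive. The covariance refers to the probability density on the unit sphere proportional to $r^{d+1}e^{-r}$. Up to $O(\varepsilon^2)$, this density equals $1+\varepsilon R(R-d-1)\zeta$, and $y^2=R^2(1-\zeta^2)(1-2\varepsilon R\zeta)$. Since $\mathbb E\zeta^2=\frac1d$ and $\mathbb E\zeta^4=\frac3{d(d+2)}$,
\begin{align*}
\operatorname{Cov}(\zeta,y^2)&=-\varepsilon R^3\Bigl(2\,\mathbb E(\zeta^2-\zeta^4)+(R-d-1)\bigl(\mathbb E\zeta^4-(\mathbb E\zeta^2)^2\bigr)\Bigr)+O(\varepsilon^2)\\
&=-\varepsilon R^3\,\frac{2(d-1)(R-1)}{d^2(d+2)}+O(\varepsilon^2).
\end{align*}
Thus $S(\varepsilon)<S(0)$ for small $\varepsilon>0$.

\emph{Step 3. The sign of $D$.} Let a proper curve generate an isoperimetric boundary. By Proposition \ref{convex}, $K$ is strictly convex and $\sin\psi>c>0$. So $\dot\theta>c$, and $K$ is bounded. Both branches join the axis to the level $y_e$. At both poles
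$$
\lambda=\lambda_0:=\frac{1-c}{k+1},
$$
and $d\lambda/dy<0$ on both branches by Lemma \ref{order}. On either branch \eqref{D} reads
\begin{equation}\label{Dy}
\frac d{dy}(y^{k+1}D)=P\,y^{k+1}D+g\,y^k\cos^2\psi,\qquad g=2\lambda\sin^2\psi-c,
\end{equation}
with $P$ integrable on $(0,y_e)$. If $2\lambda_0\le c$, then $g<0$ and $D<0$ on $(0,s_e]$, contrary to Lemma \ref{refl} b). So $2\lambda_0>c$, that is,
\begin{equation}\label{l0}
\lambda_0>\frac1{d+1},
\end{equation}
and $D>0$ near both poles.

Suppose that on one of the branches $D$ has a smallest zero $y_*\in(0,y_e)$. We claim that $D<0$ on $(y_*,y_e]$. At $y_*$ we have $g\le0$, and $dg/dy<0$ by \eqref{psi}. So $D<0$ just above $y_*$. At any zero of $D$,
$$
\lambda=\Phi(\sin\psi),\qquad\Phi(z)=\frac{z-c}{k+z^2}.
$$
On $(0,1]$ the function $\Phi$ either increases, or first increases and then decreases, and $\Phi(1)=\lambda_0$. So it is increasing on $\{\Phi<\lambda_0\}$. At a next zero of $D$ both $\lambda$ and $\sin\psi$ would therefore be smaller than at $y_*$. Then $g<0$ near that zero, which is incompatible with \eqref{Dy}. This proves the claim.

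Thus either $D\ge0$ everywhere, or $D$ has the signs $+,-,+$ along the curve, with one zero on each branch.

\emph{Step 4. $K$ lies inside a conic.} We show that $U=1/r$ satisfies
\begin{equation}\label{inside}
W(\zeta):=U(\zeta)-\lambda_0-U_\zeta(1)\,\zeta\ge0,\qquad-1\le\zeta\le1.
\end{equation}
By \eqref{conic}, $W(1)=W_\zeta(1)=0$. If $D\ge0$, then $W$ is convex and we are done. Otherwise let $y_*$ be the zero of $D$ on the ascending branch, and put $p=U_\zeta(1)-U_\zeta(-1)$.

Suppose that $p<0$. Then $\psi_2<\psi_1$ for small $y$, since $\cot\psi=yU_\zeta$. By Lemma \ref{refl} b), the function
$$
F_2-F_1=\int_0^y(\sin\psi_2-\sin\psi_1)z^k\,dz
$$
is positive at $y_*$. So there is a smallest level in $(0,y_*)$ with $\psi_1=\psi_2$. There $\lambda_2<\lambda_1$, so \eqref{touch} gives $D_2>D_1>0$ and $\frac d{dy}(\psi_2-\psi_1)<0$. This is impossible, since $\psi_2<\psi_1$ below this level.

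So $p\ge0$. By \eqref{conic}, $W(-1)=p$ and $W_\zeta(-1)=-p$. On the first arc where $D>0$, convexity gives $W\ge0$. The last such arc lies in the descending branch, where $\zeta<0$, and on it convexity gives $W\ge-p\zeta\ge0$. Between these arcs $W$ is concave. This proves \eqref{inside}.

\emph{Step 5. The measure of $K$.} Put $\Psi(u)=\mu(B_{1/u})$ and $u_*=1/(d+1)$. The function $-d\Psi/du$ is proportional to $u^{-d-1}e^{-1/u}$. For $0<z<1$ it is larger at $u_*(1+z)$ than at $u_*(1-z)$, because
$$
\log\frac{1+z}{1-z}<\frac{2z}{1-z^2}.
$$
So $\Psi(u_*(1+z))+\Psi(u_*(1-z))$ decreases in $z$. Letting $z\to1$, we see that $\mu(B_{d+1})>1/2$. It also follows that $\Psi(u_1)+\Psi(u_2)<2\Psi(u_*)$ whenever $u_1,u_2>0$ and $u_1+u_2>2u_*$. By \eqref{l0} and \eqref{inside}, $U(\zeta)+U(-\zeta)>2u_*$. Hence
$$
\mu(K)=\tfrac12\,\mathbb E\bigl[\Psi(U(\zeta))+\Psi(U(-\zeta))\bigr]<\mu(B_{d+1}).
$$

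Now let $R\ge d+1$. By Theorem \ref{star} and the last inequality, an isoperimetric set of measure $\mu(B_R)$ is bounded by a sphere about the origin. By Step 2 it is not the exterior of a ball, so it is $B_R$. The first assertion of the theorem follows from Theorem \ref{star} and Steps 1--3.
\end{proof}

\subsection{The sub-Gaussian case}

\begin{theorem}\label{sub}
Let $1<\alpha<2$. Every isoperimetric hypersurface of $\mu_\alpha$ bounds a convex set $K$ with $\mu_\alpha(K)\ge1/2$, which is strictly convex unless it is a half-space through the origin.
\begin{itemize}
\item[1)] If $\alpha\ge3/2$, then $K$ is unbounded.
\item[2)] If $\alpha<3/2$, then $K$ is bounded whenever $\mu_\alpha(K)>\mu_\alpha\{x_1<r_*\}$, where
$$
r_*^\alpha=\frac{d-1}{1-\sin\pi(\alpha-1)}.
$$
\item[3)] There is $\alpha_0(d)>1$ such that $K$ is always bounded for $\alpha<\alpha_0(d)$.
\end{itemize}
\end{theorem}
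\begin{proof}
The first assertion follows from Theorem \ref{star} and Proposition \ref{convex}. Spheres are excluded because $v''>0$, so in 1) and 2) we need only consider proper curves.

1) If $K$ is bounded, then $\varphi$ reaches $\pi$ at some $s_e$. By \eqref{beta}, $\sin(\varphi+\psi)=(2\beta-1)\sin\theta$. So $0\le\beta<1/2$ on the set
$$
J=\{s\in(0,s_e]:\varphi+\psi>\pi\},
$$
which contains $s_e$. Since $a\ge1/2$ and $\sigma>c$, formula \eqref{q} gives $q>0$ on $J$. The left endpoint of a component of $J$ is either $0$, or a point where $\beta=1/2$ and
$$
0\le(\varphi+\psi)'=2\kappa-\frac{\sin\psi}r=2D.
$$
By \eqref{D}, $D>0$ on $J$. This contradicts Lemma \ref{refl} a) with $s_0=0$.

2) Let $K$ be unbounded. Since $\sin\psi>cr^{-a}$,
$$
\pi\ge\int_{r_0}^\infty\tan\psi\,\frac{dr}r\ge\frac1a\arcsin\frac{c}{r_0^a}.
$$
As $a<1/2$, this gives $c\le r_0^a\sin\pi a$. The initial point of the curve is nearest to the origin, so $\kappa(0)\le1/r_0$, and
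$$
c=r_0^a-(d-1)\kappa(0)\ge r_0^a-\frac{d-1}{r_0}.
$$
Hence $r_0\le r_*$. By convexity, $K\subset\{x_1<r_*\}$.

3) Suppose that $\alpha_j\downarrow1$ and that the corresponding sets $K_j$ are unbounded. Their closures contain rays from the origin. By 2), the numbers $t_j=\mu_{\alpha_j}(K_j)\ge1/2$ stay away from $1$. Along a subsequence, $K_j$ converges locally to an unbounded convex set $K$ with $\mu_1(K)=t=\lim t_j\in[1/2,1)$. Dilations of a compact convex minimizer for $\mu_1$ show that $\limsup\I_{\mu_{\alpha_j}}(t_j)\le\I_{\mu_1}(t)$. By lower semicontinuity of perimeter, $K$ is isoperimetric for $\mu_1$. This contradicts Theorem \ref{expo}.
\end{proof}

\end{document}
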